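\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{The cost of coloring the edges of graphs and hypergraphs online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\geq 2$ and suppose that the edges of a linear $k$-uniform hypergraph on $n$ vertices with maximum degree at most $D$ arrive in an arbitrary fixed order and have to be properly colored on arrival. Assume that $n$ is neither very small nor very large compared to $D$. For graphs, we show that the best randomized algorithm uses $D+\Theta(\sqrt{D\log D})$ colors. This improves both the known lower bound and the known upper bound and determines the order of the error term. For every $k$, we show that $D+O(D^{1-1/k}(\log D)^{1/k})$ colors suffice and that the exponent $1-1/k$ is optimal. We also obtain an online version of the Pippenger--Spencer theorem, and we show that the optimal competitive ratio for matchings in $D$-regular graphs under edge arrivals is $1-\Theta(\sqrt{(\log D)/D})$.
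\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\cH$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, on $n$ vertices with maximum degree at most $D$. Consider the following task, which Bar-Noy, Motwani and Naor~\cite{BMN} introduced for graphs in 1992. An algorithm knows $n$ and $D$ and sees the edges of $\cH$ one at a time. It has to color each edge immediately and irrevocably, and intersecting edges must receive different colors. The algorithm may use randomness. The hypergraph and the order of its edges are arbitrary, but they are fixed in advance.

We mostly consider \emph{linear} $k$-graphs, in which any two edges share at most one vertex. For $k=2$, these are the simple graphs. Let $\chi_k(n,D)$ denote the least expected number of colors that such an \emph{online} algorithm can guarantee for all linear inputs.

By Vizing's theorem, $D+1$ colors suffice for a graph that is known in advance, while the greedy online algorithm may need $2D-1$. Bar-Noy, Motwani and Naor conjectured that $(1+o(1))D$ colors suffice online if $D=\omega(\log n)$. More specifically, they proposed to choose uniformly among the available colors of a palette of size $D+O(\sqrt D\log n)$, see also~\cite{KLSST}. Blikstad, Svensson, Vintan and Wajc~\cite{BSVW24} proved the asymptotic conjecture with an algorithm that with high probability uses
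\[
D+O\bigl(D^{3/4}(\log D)^{1/2}+D^{2/3}(\log n)^{1/3}\bigr)
\]
colors. The best lower bound in the literature is $D+\Omega(\sqrt D)$, see~\cite{CPW,CW}. This leaves the following problem.

\begin{problem}\label{problem}
Determine the order of magnitude of $\chi_2(n,D)-D$.
\end{problem}

We solve Problem~\ref{problem} unless $n$ is below $12D$ or extremely large. It turns out that neither of the two bounds above is tight.

\begin{theorem}\label{thm:graphs}
There exist $c,C>0$ such that for all sufficiently large $D$ and all $n$ with $12D\leq n\leq\exp(\sqrt{D/\log D})$, we have
\[
D+c\sqrt{D\log D}\leq\chi_2(n,D)\leq D+C\sqrt{D\log D}.
\]
\end{theorem}

The upper bound is a special case of our result for hypergraphs. Throughout, implicit constants depend only on $k$.

\begin{theorem}\label{thm:upper}
Let $k,n\geq2$ and $D\geq3$. There is an online algorithm that colors every linear $k$-graph on $n$ vertices with maximum degree at most $D$ using at most
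\[
D+O\Bigl(D^{1-1/k}(\log D)^{1/k}+\log n\cdot\log\Bigl(2+\frac{D}{\log n}\Bigr)\Bigr)
\]
colors, both in expectation and with probability at least $1-1/n$.
\end{theorem}

If we use the greedy algorithm for $D\leq\log n$, then Theorem~\ref{thm:upper} shows that $D+O(\sqrt{D\log n})$ colors suffice for all graphs. So the palette size proposed in~\cite{BMN} is attainable, although we use a different algorithm. The exponent in Theorem~\ref{thm:upper} is optimal for every uniformity.

\begin{theorem}\label{thm:lower}
Let $k\geq2$. If $D$ is sufficiently large and $n\geq k^2D^2$, then
\[
\chi_k(n,D)\geq D+\frac{D^{1-1/k}}{20k}.
\]
\end{theorem}

Pippenger and Spencer~\cite{PS} proved that $(1+o(1))D$ colors suffice offline whenever every pair of vertices lies in $o(D)$ edges. By our next theorem, such a coloring can be found online if $D=\omega(\log n)$.

\begin{theorem}\label{thm:codegree}
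Let $k,n\geq2$, $D\geq3$ and $1\leq\mu\leq D$. Consider the $k$-graphs on $n$ vertices with maximum degree at most $D$ in which every pair of vertices lies in at most $\mu$ edges. There is an online algorithm that colors each of them using at most
\[
D+O\Bigl(D\Bigl(\frac{\mu}{D}\Bigr)^{1/(k+2)}+\log n\cdot\log\Bigl(2+\frac{D}{\log n}\Bigr)\Bigr)
\]
colors, both in expectation and with probability at least $1-1/n$.
\end{theorem}

All our bounds come from bounds for a single color class. An \emph{online matching algorithm} irrevocably selects or rejects each arriving edge, subject to the selected edges being disjoint. In~\cite{BSVW24}, it is shown that every edge of a graph can be selected with probability at least $1/(D+q)$ where $q=O(D^{3/4}(\log D)^{1/2})$, and it is noted that $q=\Omega(\sqrt D)$ is necessary by~\cite{CW}. We close this gap as well.

\begin{theorem}\label{thm:matching}
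Let $k\geq2$ and let $D$ be sufficiently large.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an online matching algorithm that selects each edge of every linear $k$-graph with maximum degree at most $D$ with probability at least $1/(D+O(D^{1-1/k}(\log D)^{1/k}))$.
\item For every online matching algorithm, there is a $D$-regular bipartite graph on $12D$ vertices, together with an order of its edges, for which the expected number of uncovered vertices exceeds $10^{-7}\sqrt{D\log D}$.
\end{enumerate}
\end{theorem}

Regular bipartite graphs have perfect matchings. Hence the optimal competitive ratio for matchings in $D$-regular graphs under edge arrivals is $1-\Theta(\sqrt{(\log D)/D})$.

\subsection{The history of online edge coloring and of self-correcting processes}

Bar-Noy, Motwani and Naor~\cite{BMN} showed that the greedy algorithm is optimal when $D$ is very small in terms of $n$. Progress for larger $D$ first came in restricted models. For random arrival orders, see~\cite{AMSZ,BMM,BGW,DGS}. For bipartite graphs in which the vertices of one side arrive together with all their edges, Cohen and Wajc~\cite{CW} studied matchings in the regular case. Cohen, Peng and Wajc~\cite{CPW} then obtained $(1+o(1))D$ colors in this model by removing one matching after another. Saberi and Wajc~\cite{SW} improved on the greedy algorithm for general vertex arrivals.

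For arbitrary edge arrivals, Kulkarni, Liu, Sah, Sawhney and Tarnawski~\cite{KLSST} reached $(\frac{e}{e-1}+o(1))D$ colors before the asymptotic conjecture was proved in~\cite{BSVW24}. Later, Blikstad, Svensson, Vintan and Wajc~\cite{BSVW25} obtained $(1+o(1))D$ colors deterministically for $D=\omega(\log n)$ and with randomness for $D=\omega(\sqrt{\log n})$. Our theorems do not imply these two results.

We are not aware of earlier online results of this kind for $k\geq3$. The exponent $1-1/k$ is the one in the offline bound of Molloy and Reed~\cite{MR}. Offline, it can be improved in a wide range of parameters, as Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} showed. Theorem~\ref{thm:lower} shows that no such improvement is possible online.

A similar gap between the exponents $3/4$ and $1/2$ occurred for the triangle-removal process. An analysis that lets the fluctuations of the degrees persist stops at $n^{7/4+o(1)}$ remaining edges, see Bennett and Bohman~\cite{BB}. Bohman, Frieze and Lubetzky~\cite{BFL} reached the correct value $n^{3/2+o(1)}$ by showing that these fluctuations correct themselves. Joos and K\"uhn~\cite{JK} did so for the removal of any strictly $k$-balanced hypergraph. Central to their proof is a calibration of the permitted errors which ensures that the restoring drift of each tracked quantity is not destroyed by the other quantities.

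This principle from~\cite{JK} is the starting point of our upper bounds. We do not need the chains of overlapping copies used there. Since we may design the process, we build the restoring drift into the algorithm and calibrate its strength.

\section{Outline of the proof}

This section is informal. We begin with the matching algorithm of~\cite{BSVW24}, written for hypergraphs. Let $K=D+O(q)$, where $q$ is the desired error term. Every vertex $v$ has a weight $Z_v$, which is initially $1$. An arriving edge $e$ is selected with probability $P_e=K^{-1}\prod_{v\in e}Z_v$. The weights of its vertices are then set to $0$ if $e$ is selected and divided by $1-P_e$ otherwise. The weights are martingales, and every edge is selected with probability $1/K$, provided that the numbers $P_e$ never exceed $1$.

While $v$ is uncovered, each edge $e\ni v$ decreases $K/Z_v$ by $z_{e,v}=\prod_{u\in e\setminus\{v\}}Z_u$, which has mean $1$. So we need the sum of these decrements to exceed its mean by at most $O(q)$. For graphs, there are up to $D$ decrements, each with variance up to about $D/q$. Even if they were independent, this would require $q$ to be at least about $D^{2/3}$.

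To prevent this accumulation, every vertex records the deviation in a \emph{credit} $r_v$. It slows down its edges when the credit is low and speeds them up when the credit is high. A random walk with step variance $M$ stays within distance about $q$ if it has a restoring drift of order $M/q$. Accordingly, $v$ changes $P_e$ by a relative amount of order $M_{e,v}/q$, where $M_{e,v}$ is a deterministic upper bound for $z_{e,v}$.

The danger is that a correction made by $u$ disturbs every other vertex $v$ of the edge. However, $M_{e,u}$ contains the bound for $Z_v$ as a factor, and this bound is small as long as $v$ has many edges to come. If $v$ can still receive $j$ edges, then $M_{e,u}/q\leq\sigma q/(j+q)$, where $\sigma=K^{k-1}/q^k$. So the total disturbance at $v$ is $O(\sigma q\log D)$. For $q^k\approx D^{k-1}\log D$, this is $O(q)$, and $v$ does not need to react to it. The corrections therefore do not trigger further corrections, and we can analyze each credit by itself on suitable critical intervals.

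For graphs, the logarithm from this harmonic sum cannot be avoided. Suppose that all remaining edges at two equally large vertex sets run between these sets. Then a difference between their numbers of uncovered vertices can never be repaired. Splitting both sets at random creates a relative difference of order $D^{-1/2}$. Random imbalances of this size also underlie the lower bound in~\cite{CW}. We arrange that the same vertices undergo $\Theta(\log D)$ such splits, and we show that the algorithm cannot prevent the variances from adding up.

\section{Organization of the paper}

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:process}, we define the matching process and state our main technical result, Theorem~\ref{thm:technical}. Section~\ref{sec:sums} provides a maximal inequality for the decrements at a vertex. We use it in Section~\ref{sec:credit} to control the credits, and we prove Theorem~\ref{thm:technical} in Section~\ref{sec:technical}. Section~\ref{sec:reduction} passes from matchings to colorings. The lower bound for graphs is proved in Section~\ref{sec:splitting}, which can be read independently. The remaining deductions, including Theorem~\ref{thm:lower}, are in Section~\ref{sec:main}.

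\section{Notation}\label{sec:notation}

Logarithms are natural, and $x_+:=\max\{x,0\}$. We write $d(v)$ for the degree of $v$ in the whole input, and $\|X\|_6:=(\bE|X|^6)^{1/6}$. A vertex is \emph{covered} once it lies in a selected edge. A guarantee that holds for every fixed input also holds for a random input that is independent of the random choices of the algorithm. We use this without further comment.

\section{Matching process}\label{sec:process}

Our goal until the end of Section~\ref{sec:technical} is the following statement.

\begin{theorem}\label{thm:technical}
For every $k\geq2$, there exists $C>0$ such that for all real $D\geq3$, there is an online matching algorithm that covers each vertex $v$ of every linear $k$-graph with maximum degree at most $D$ with probability at least
\[
\frac{d(v)}{D}-C\Bigl(\frac{\log D}{D}\Bigr)^{1/k}.
\]
\end{theorem}

By increasing $C$, we may assume that $D$ is an integer that is sufficiently large in terms of $k$. Fix an input with edges $e_1,\ldots,e_T$, listed in their order of arrival. Let
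\[
q:=2D^{1-1/k}(\log D)^{1/k},\qquad K:=D+3q,\qquad \sigma:=\frac{K^{k-1}}{q^k}\leq\frac{1}{k\log D}.
\]
In particular, $(1+\sigma)^k\leq2$. For an edge $e$ and $v\in e$, let $d_{e,v}$ be the number of edges containing $v$ that arrive before $e$, and set
\[
M_{e,v}:=\prod_{u\in e\setminus\{v\}}\frac{K}{D-d_{e,u}+q},\qquad
\eta_{e,v}:=\frac{\sigma q}{D-d_{e,v}+q},\qquad
w_{e,v}:=(1+\eta_{e,v})^{k-1}.
\]
These numbers are deterministic, and they are known when $e$ arrives. Each factor of $M_{e,v}$ lies in $[1,K/q]$, and $\sum_{j=1}^D1/(j+q)\leq\log D$. This yields the following observation.

\begin{observation}\label{obs:parameters}
For every edge $e$ and all distinct $u,v\in e$, we have
\[
1\leq M_{e,v}\leq\sigma q,\qquad \frac{M_{e,u}}{q}\leq\eta_{e,v}\leq\sigma,\qquad 1\leq w_{e,v}\leq1+k\eta_{e,v}.
\]
Moreover, $\sum_{e\ni v}\eta_{e,v}\leq q/k$ for every vertex $v$.
\end{observation}

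Initially, every vertex $v$ has \emph{weight} $Z_v=1$ and \emph{credit} $r_v=q$. When an edge $e$ arrives, we perform the following steps.
\begin{enumerate}[label=(\arabic*)]
\item For $v\in e$, let
\[
z_{e,v}:=\prod_{u\in e\setminus\{v\}}Z_u\qquad\text{and}\qquad
\alpha_{e,v}:=\Bigl(1+\frac{M_{e,v}}{q}\Bigl(1-\frac{q^2}{r_v^2}\Bigr)\Bigr)_+,
\]
and let $P_e:=K^{-1}\prod_{v\in e}\alpha_{e,v}Z_v$.
\item For every $v\in e$, covered or not, add $w_{e,v}(1-\alpha_{e,v}z_{e,v})$ to $r_v$.
\item With probability $P_e$, select $e$ and set $Z_v:=0$ for all $v\in e$. Otherwise, reject $e$ and divide $Z_v$ by $1-P_e$ for all $v\in e$.
\end{enumerate}
Covered vertices have weight $0$, so the selected edges form a matching. We write $Z_v(t)$ and $r_v(t)$ for the values after $t$ edges, and $d_t(v)$ for the number of edges among the first $t$ that contain $v$. The process is well-defined by the following lemma.

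\begin{lemma}\label{lem:invariant}
For all $1\leq t\leq T$ and all vertices $v$, we always have
\[
P_{e_t}\leq2\sigma,\qquad 0<\frac{r_v(t-1)}{2}\leq r_v(t)\leq r_v(t-1)+2,\qquad Z_v(t)\leq\frac{K}{D-d_t(v)+q}.
\]
\end{lemma}

\begin{proof}
We use induction on $t$. At time $0$, the credits are positive and the last inequality holds. Let $e:=e_t$. It suffices to consider $v\in e$. By induction, $z_{e,v}\leq M_{e,v}$ and
\[
P_e\leq K^{-1}(1+\sigma)^k(K/q)^k\leq2\sigma.
\]

Let $r:=r_v(t-1)$ and $M:=M_{e,v}$. The credit increases by at most $w_{e,v}\leq2$, and it can only decrease if $\alpha_{e,v}>0$. In this case $Mq/r^2<1+M/q\leq2$. Together with $M\leq\sigma q$, this gives $M^2\leq2\sigma r^2$. Hence the credit decreases by at most $(1+\sigma)^kM\leq2\sqrt{2\sigma}\,r\leq r/2$.

Finally, suppose that $v$ is uncovered after step $t$. Observation~\ref{obs:parameters} gives $\prod_{u\in e\setminus\{v\}}\alpha_{e,u}\leq w_{e,v}$, so
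\[
\frac{K}{Z_v(t-1)}-\frac{K}{Z_v(t)}=\frac{KP_e}{Z_v(t-1)}\leq w_{e,v}\alpha_{e,v}z_{e,v}=w_{e,v}+r_v(t-1)-r_v(t).
\]
The same holds for all earlier edges at $v$. Summing over these edges and using $\sum_{f\ni v}(w_{f,v}-1)\leq q$, we obtain
\[
\frac{K}{Z_v(t)}\geq K-(d_t(v)+q)-q+r_v(t)\geq D-d_t(v)+q.\qedhere
\]
\end{proof}

\section{Sums of weights}\label{sec:sums}

We will need expectations in which the outcomes are weighted by $Z_S(t):=\prod_{u\in S}Z_u(t)$. In this section, fix a vertex $v$, a set $S\ni v$ and a time $t$ such that either
\begin{equation}\label{eq:cases}
S=\{v\}\text{ and }t=T,\qquad\text{or}\qquad S=e_{t+1}.
\end{equation}
By linearity, each of $e_1,\ldots,e_t$ has at most one vertex in $S$. Let $\cG$ be the set of those among these edges that meet $S$. Then $Z_S(t)=\prod_{g\in\cG}(1-P_g)^{-1}$ if all edges in $\cG$ are rejected, and $Z_S(t)=0$ otherwise. Comparing the probabilities of individual outcomes, we see that
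\[
\bQ[\mathcal E]:=\bE[Z_S(t)\mathbf 1_{\mathcal E}]
\]
defines a probability measure on the outcomes of the first $t$ steps. It is the law of the process in which the edges in $\cG$ are always rejected, with the usual updates, while every other edge $g$ is selected with probability $P_g$. In the rest of this section, all expectations and norms refer to $\bQ$.

Let $f_1,\ldots,f_d$ be the edges among $e_1,\ldots,e_t$ that contain $v$, in their order of arrival. We abbreviate $M_{f_i,v}$, $w_{f_i,v}$, $z_{f_i,v}$ and $\alpha_{f_i,v}$ to $M_i$, $w_i$, $z_i$ and $\alpha_i$. The forced rejections may bias $z_i$. To remove this bias, let $\cG_i$ be the set of edges in $\cG$ that arrive before $f_i$ and meet $f_i\setminus\{v\}$, and let
\[
y_i:=z_i\prod_{g\in\cG_i}(1-P_g)\qquad\text{and}\qquad\pi_i:=\sum_{g\in\cG_i}P_g.
\]

\begin{lemma}\label{lem:bias}
If $S=\{v\}$, then $y_i=z_i$ for all $i$. In both cases in~\eqref{eq:cases}, we have $\bQ$-almost surely
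\[
\pi_i\leq\frac{2k}{\log D},\qquad z_i\leq(1+2\pi_i)y_i,\qquad\sum_{i=1}^d\pi_i\leq k\log D.
\]
\end{lemma}

\begin{proof}
An edge in $\cG_i$ contains a vertex of each of the disjoint sets $S$ and $f_i\setminus\{v\}$. By linearity, $|\cG_i|\leq k^2$, and $\cG_i=\emptyset$ if $S=\{v\}$. Thus $\pi_i\leq2k^2\sigma\leq2k/\log D$, and $y_i\geq(1-\pi_i)z_i$ gives the second inequality. The sets $f_i\setminus\{v\}$ are pairwise disjoint, so every edge lies in at most $k$ of the sets $\cG_i$. Hence
\[
\sum_i\pi_i\leq k\sum_{g\in\cG}P_g\leq k\log Z_S(t)\leq k\log D,
\]
since $Z_S(t)\leq(K/q)^k=\sigma K\leq D$.
\end{proof}

Fix deterministic coefficients $c_1,\ldots,c_d\in[0,2]$. For $I\subseteq\{1,\ldots,d\}$, let
\[
X_I:=\sum_{i\in I}c_i(y_i-1)\qquad\text{and}\qquad M(I):=\sum_{i\in I}M_i.
\]

\begin{lemma}\label{lem:moment}
Suppose that $M(I)\leq2b^2$ and $M_i\leq b$ for all $i\in I$. Then $\|X_I\|_6=O(b)$.
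\end{lemma}

\begin{proof}
Suppose that $f_i=e_{t_i}$. For $s<t_i$, let
\[
y_i(s):=Z_{f_i\setminus\{v\}}(s)\prod_{g\in\cG_i\cap\{e_1,\ldots,e_s\}}(1-P_g),
\]
and for $s\geq t_i$, let $y_i(s):=y_i$. An edge $g$ that arrives before $f_i$ has at most one vertex in $f_i\setminus\{v\}$. It changes $y_i(\cdot)$ only if it has one and $g\notin\cG$. In that case, it multiplies $y_i(\cdot)$ by $0$ with probability $P_g$ and by $1/(1-P_g)$ otherwise. So $y_i(\cdot)$ is a martingale that starts at $1$, and by Lemma~\ref{lem:invariant} it takes values in $[0,M_i]$. Each edge meets at most $k$ of the sets $f_i\setminus\{v\}$, so it affects at most $k$ of these martingales.

For $i\in I$, let $|\theta_i|\leq1/(kM_i)$ and define
\[
\varphi_i(y):=1+\frac{\exp(k\theta_iM_i)-1}{M_i}\,y.
\]
By convexity, $\varphi_i(y)\geq\exp(k\theta_iy)$ on $[0,M_i]$. In particular, $\varphi_i(y_i(s))$ is a positive martingale. In one step, $\prod_{i\in I}\varphi_i(y_i(s))^{1/k}$ is multiplied by the geometric mean of $k$ factors with conditional expectation $1$, some of which may be constant. By the AM--GM inequality, this product is a supermartingale. Using $\exp(x)-1\leq x+x^2$ for $|x|\leq1$, we conclude that
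\[
\bE_{\bQ}\exp\Bigl(\sum_{i\in I}\theta_iy_i\Bigr)\leq\prod_{i\in I}\varphi_i(1)^{1/k}\leq\exp\Bigl(\sum_{i\in I}(\theta_i+k\theta_i^2M_i)\Bigr).
\]
Taking $\theta_i=c_i/(2kb)$ and then $\theta_i=-c_i/(2kb)$, we obtain $\bE_{\bQ}\exp(|X_I|/(2kb))\leq2\exp(2/k)$. This implies the claim.
\end{proof}

We need to bound the sums over all \emph{final segments} $\{i\in I:i>j\}$ of $I$ simultaneously. The variables $y_i-1$ need not be martingale differences in $i$, and a union bound would cost a logarithmic factor. We therefore use chaining with a truncation at every level, as in the bracketing argument of Ossiander~\cite{O}.

\begin{lemma}\label{lem:maximal}
Suppose that $M(I)\leq b^2$ and $M_i\leq b$ for all $i\in I$. Then $\|\max_F|X_F|\|_6=O(b)$, where $F$ ranges over the final segments of $I$.
\end{lemma}

\begin{proof}
For $\ell\geq0$, let $b_\ell:=2^{-\ell/2}b$. For $i\in I$, let $\ell(i)$ be the largest $\ell$ with $M_i\leq b_\ell$, and let
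\[
x_i:=b^{-2}\sum_{j\in I,\,j\geq i}M_j\in(0,1].
\]
For a dyadic interval $J=(a2^{-\ell},(a+1)2^{-\ell}]\subseteq(0,1]$ of level $\ell$, let
\[
A_J:=\{i\in I:x_i\in J,\ \ell(i)\geq\ell\}\qquad\text{and}\qquad B_J:=\{i\in I:x_i\in J,\ \ell(i)=\ell\}.
\]
For $i\in A_J$, we have $1\leq M_i\leq b_\ell$ and hence $M_i\leq b_\ell^2$. The elements of $A_J$ other than the largest contribute at most $2^{-\ell}b^2=b_\ell^2$ to $M(A_J)$. Thus $M(A_J)\leq2b_\ell^2$. By Lemma~\ref{lem:moment}, both $\|X_{A_J}\|_6$ and $\|X_{B_J}\|_6$ are $O(b_\ell)$.

For $i\in B_J$, we have $M_i>b_\ell/\sqrt2$, so $|B_J|\leq3b_\ell$. Every summand $c_i(y_i-1)$ is at least $-2$. Therefore
\begin{equation}\label{eq:bracket}
|X_B|\leq|X_{B_J}|+6b_\ell\qquad\text{for all }B\subseteq B_J.
\end{equation}

A non-empty final segment has the form $F=\{i\in I:x_i\leq x\}$ with $x\in(0,1]$. Let $J_\ell$ be the dyadic interval of level $\ell$ that contains $x$. For $\ell\geq1$, let $J_\ell':=J_{\ell-1}\setminus J_\ell$. Every $i\in F$ either satisfies $x_i\in J_{\ell(i)}$, or satisfies $x_i\in J_\ell'$ for exactly one $\ell\leq\ell(i)$. Hence $F$ is the disjoint union of subsets of the sets $B_{J_\ell}$ and of those sets $A_{J_\ell'}$ for which $J_\ell'$ lies to the left of $J_\ell$. With~\eqref{eq:bracket}, this gives
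\[
\max_F|X_F|\leq\sum_{\ell\geq0}\Bigl(\max_J|X_{A_J}|+\max_J|X_{B_J}|+6b_\ell\Bigr),
\]
where $J$ ranges over the $2^\ell$ intervals of level $\ell$. The norm of the $\ell$-th summand is $O(2^{\ell/6}b_\ell)=O(2^{-\ell/3}b)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $\kappa,h>0$ with $\kappa h\geq1$, and suppose that $M_i\leq1/\kappa$ for all $i\in I$. Then
\[
\bQ\bigl[\,|X_F|\geq h+\kappa M(F)\text{ for some final segment $F$ of $I$}\,\bigr]=O((\kappa h)^{-3}).
\]
\end{lemma}

\begin{proof}
For $s\geq0$, let $I_s$ be the longest final segment with $M(I_s)\leq2^sh/\kappa$. Lemma~\ref{lem:maximal} applies to $I_s$ with $b:=(2^sh/\kappa)^{1/2}\geq1/\kappa$. If $|X_F|\geq h+\kappa M(F)$ and $s$ is minimal with $F\subseteq I_s$, then $|X_F|\geq2^{s-1}h$. By Markov's inequality, the probability in question is at most
\[
\sum_{s\geq0}O\Bigl(\frac{(2^sh/\kappa)^3}{(2^sh)^6}\Bigr)=O((\kappa h)^{-3}).\qedhere
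\]
\end{proof}

\section{Self-correction}\label{sec:credit}

We now show that the credits stay of order $q$ under the measures from Section~\ref{sec:sums}. As in the critical interval method, we look at the last time at which a credit entered a range where the feedback pushes it back. We keep the notation of Section~\ref{sec:sums}. We write $r_i$ for the credit of $v$ after the arrival of $f_i$, and $r_0:=q$.

\begin{lemma}\label{lem:high}
For every vertex $v$, we have $\bE[Z_v(T)r_v(T)]=O(q)$.
\end{lemma}

\begin{proof}
Let $S:=\{v\}$ and $t:=T$, so that we have to bound $\bE_{\bQ}[r_d]$. Let $\kappa:=1/(2q)$ and $c_i:=w_i(1+\kappa M_i)\in[0,2]$. Let $h\geq2q$ and suppose that $r_d\geq2q+2+h$.

Let $j$ be the last index with $r_j\leq2q$. Then $r_{j+1}\leq2q+2$ by Lemma~\ref{lem:invariant}. For $i\geq j+2$, we have $r_{i-1}>2q$ and thus $\alpha_i\geq1+\kappa M_i$. Since $z_i=y_i$, it follows that
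\[
r_i-r_{i-1}\leq w_i-c_iy_i\leq-c_i(y_i-1)-\kappa M_i.
\]
So $F:=\{j+2,\ldots,d\}$ satisfies $-X_F\geq h+\kappa M(F)$. Lemma~\ref{lem:drift} yields $\bQ[r_d\geq2q+2+h]=O((q/h)^3)$. Integrating over $h$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:low}
Let $0\leq t<T$, let $e:=e_{t+1}$ and let $v\in e$. Then $\bE[Z_e(t)\,q^2/r_v(t)^2]=O(1)$.
\end{lemma}

\begin{proof}
Let $S:=e$, so that we have to bound $\bE_{\bQ}[q^2/r_d^2]$. It suffices to show that
\begin{equation}\label{eq:lowtail}
\bQ[r_d\leq\rho]=O((\rho/q)^3)\qquad\text{for all }0<\rho\leq\frac{q}{2048k^2}.
\end{equation}
Fix such a $\rho$. Let $\kappa:=q/(64\rho^2)$ and $I:=\{i:2\kappa M_i\leq1\}$. Let $c_i:=w_i(1-\kappa M_i)_+\in[0,2]$.

Suppose that $r_d\leq\rho$, and let $j$ be the last index with $r_j\geq4\rho$. Then $r_{j+1}\geq2\rho$ by Lemma~\ref{lem:invariant}. For $i\geq j+2$, we have $r_{i-1}<4\rho$. Since $q/(16\rho^2)-1/q\geq2\kappa$, this gives $\alpha_i\leq(1-2\kappa M_i)_+$. In particular, the credit increases at these steps unless $i\in I$. For $F:=\{i\in I:i\geq j+2\}$, we obtain
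\begin{equation}\label{eq:crossing}
\rho\leq r_{j+1}-r_d\leq\sum_{i\in F}w_i\bigl((1-2\kappa M_i)z_i-1\bigr).
\end{equation}

Next, we spend half of the drift on replacing $z_i$ by $y_i$. We claim that for all $i\in I$,
\begin{equation}\label{eq:replace}
(1-2\kappa M_i)z_i\leq(1-\kappa M_i)y_i+\frac{8k\pi_i}{\kappa\log D}.
\end{equation}
By Lemma~\ref{lem:bias}, the left side is at most $(1-2\kappa M_i+2\pi_i)y_i$. This proves~\eqref{eq:replace} if $2\pi_i\leq\kappa M_i$. Otherwise, $y_i\leq M_i<2\pi_i/\kappa\leq4k/(\kappa\log D)$, and~\eqref{eq:replace} follows again.

Since $w_i\leq2$ and $\sum_i\pi_i\leq k\log D$, the last terms in~\eqref{eq:replace} contribute at most $16k^2/\kappa\leq\rho/2$ to~\eqref{eq:crossing}. Hence
\[
\frac\rho2\leq\sum_{i\in F}(c_iy_i-w_i)\leq X_F-\kappa M(F).
\]
Now Lemma~\ref{lem:drift} with $h:=\rho/2$ gives~\eqref{eq:lowtail}, because $\kappa h=q/(128\rho)\geq1$.
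\end{proof}

\section{Proof of Theorem~\ref{thm:technical}}\label{sec:technical}

Lemma~\ref{lem:high} bounds what a vertex loses through its own corrections, and Lemma~\ref{lem:low} bounds what it loses through the corrections of its neighbors.

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Fix a vertex $v$ and an edge $e\ni v$. Weights and credits without a time argument are evaluated just before $e$ arrives. By Observation~\ref{obs:parameters}, we have $\alpha_{e,u}\geq(1-\eta_{e,v}q^2/r_u^2)_+$ for $u\in e\setminus\{v\}$. Thus
\[
\prod_{u\in e\setminus\{v\}}\alpha_{e,u}\geq1-\eta_{e,v}\sum_{u\in e\setminus\{v\}}\frac{q^2}{r_u^2}\geq w_{e,v}-\eta_{e,v}\Bigl(k+\sum_{u\in e\setminus\{v\}}\frac{q^2}{r_u^2}\Bigr).
\]
We multiply by $\alpha_{e,v}Z_e$ and take expectations. Using $\alpha_{e,v}\leq2$, $\bE[Z_e]=1$ and Lemma~\ref{lem:low}, we obtain
\[
K\,\bE[P_e]\geq\bE[Z_v\,w_{e,v}\alpha_{e,v}z_{e,v}]-O(\eta_{e,v}).
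\]
The weight of $v$ is a martingale, and $w_{e,v}\alpha_{e,v}z_{e,v}$ is determined before the decision about $e$. So we may replace $Z_v$ by $Z_v(T)$ on the right. By the definition of the credit,
\[
\sum_{e\ni v}w_{e,v}\alpha_{e,v}z_{e,v}=\sum_{e\ni v}w_{e,v}+q-r_v(T)\geq d(v)-r_v(T).
\]
Summing over all $e\ni v$ and applying Observation~\ref{obs:parameters} and Lemma~\ref{lem:high}, we arrive at
\[
K\,\bP[v\text{ is covered}]\geq\bE[Z_v(T)(d(v)-r_v(T))]-O(q)\geq d(v)-O(q).
\]
As $K=D+3q$ and $d(v)\leq D$, the theorem follows.
\end{proof}

\section{From matchings to colorings}\label{sec:reduction}

Following Cohen, Peng and Wajc~\cite{CPW}, we offer each edge to a sequence of matching algorithms. We update the degree bound after every color and track a vertex only while its degree is close to this bound. This makes the reduction almost lossless.

Let $\mathcal C$ be a class of $k$-graphs that is closed under deleting edges. Let $g\colon[3,\infty)\to(0,\infty)$ be continuous and non-increasing with limit $0$. We call $g$ \emph{attainable} for $\mathcal C$ if for every real $x\geq3$, some online matching algorithm covers each vertex $v$ of every input in $\mathcal C$ with maximum degree at most $x$ with probability at least $d(v)/x-g(x)$.

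\begin{lemma}\label{lem:reduction}
Suppose that $g$ is attainable for $\mathcal C$, and let $D\geq3$ and $\ell\geq1$. Let $p(x):=g(x)+(\ell+1)/x$ and define $x_*$ by $p(x_*)=1/4$. Then there is an online algorithm with a fixed palette of at most
\[
D+(k+1)x_*+4\int_{x_*-1}^{2D}p(x)\,dx
\]
colors that, for every input in $\mathcal C$ with maximum degree at most $D$, finds a proper partial coloring in which each edge is uncolored with probability at most $4kD^2\exp(-\ell)$. The integral is read as $0$ if $x_*-1>2D$.
\end{lemma}

\begin{proof}
Note that $x_*\geq4(\ell+1)$. Let $x_1:=D+\ell$. As long as $x_i\geq x_*$, let $x_{i+1}:=x_i-1+2p(x_i)$, so that $1/2\leq x_i-x_{i+1}\leq1$. Let $N$ be the first index with $x_N<x_*$. If $N>1$, then $\ell\leq D$ and $x_N\geq x_*-1$. Hence $N\leq2D$, and for $N>1$ we have
\begin{equation}\label{eq:stages}
N-1=x_1-x_N+2\sum_{i<N}p(x_i)\leq D+x_*+4\int_{x_*-1}^{2D}p(x)\,dx.
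\end{equation}

The algorithm has $N$ stages with independent randomness, and every arriving edge is sent to stage $1$. Stage $i$ admits a received edge unless this would give some vertex more than $x_i$ admitted edges in this stage. An edge that is not admitted remains uncolored. For $i<N$, the admitted edges are the input of the matching algorithm with parameter $x_i$. The selected edges get color $i$, and the rejected edges are sent to stage $i+1$. Stage $N$ colors its admitted edges greedily with at most $kx_N\leq kx_*$ further colors. By~\eqref{eq:stages}, the palette has the required size.

Fix a vertex $v$. Let $d_i$ be the number of edges at $v$ that stage $i$ receives, and let $Y_i:=d_i-x_i+\ell$. Then $Y_1\leq0$. Let $i<N$ and condition on the randomness of the earlier stages. This determines the input of stage $i$, and in particular the number $d_i'\leq d_i$ of admitted edges at $v$.

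If $d_i'<x_i-\ell-1$, then $Y_{i+1}<0$. Otherwise, stage $i$ leaves $v$ uncovered with probability at most $p(x_i)$. If $\xi$ is the indicator of this event, then $Y_{i+1}\leq Y_i+\xi-2p(x_i)$, and
\[
\bE[\exp(\xi-2p(x_i))]\leq(1+2p(x_i))\exp(-2p(x_i))\leq1.
\]
Removing the conditioning, we obtain $\bE[\exp(Y_{i+1})]\leq\bE[\exp(Y_i)]+1$. Hence $\bE[\exp(Y_i)]\leq N$ and $\bP[d_i>x_i]\leq N\exp(-\ell)$ for all $i$. An edge remains uncolored only if one of its vertices satisfies $d_i>x_i$ for some $i$. This has probability at most $kN^2\exp(-\ell)$.
\end{proof}

\section{The splitting argument}\label{sec:splitting}

In this section, we prove Theorem~\ref{thm:matching}~(ii). Let $D$ be sufficiently large. Suppose for a contradiction that some online matching algorithm leaves in expectation at most
\[
U:=10^{-7}\sqrt{D\log D}
\]
vertices uncovered on every $D$-regular bipartite input with $12D$ vertices. We first remove the need to construct regular graphs.

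\begin{lemma}\label{lem:completion}
Consider a bipartite input with maximum degree at most $D$ and at most $3D$ vertices on each side. The expected number of vertices of degree $D$ that the algorithm leaves uncovered is at most $U$.
\end{lemma}

\begin{proof}
It suffices to extend the input by later edges to a $D$-regular bipartite graph on $12D$ vertices. Add isolated vertices so that both sides $V_1$ and $V_2$ have size $3D$, and let $V_1'$ and $V_2'$ be new sets of size $3D$. The same total number $R\leq3D^2$ of edges is missing at $V_1$ and at $V_2$.

Let the vertices of $V_2$, one after another, take their missing neighbors from $V_1'$, running cyclically through $V_1'$. No degree exceeds $D$ afterwards. Then $R+(3D^2-R)=3D^2$ edges are missing at $V_1\cup V_1'$. Distribute these over $V_2'$ in the same way. The resulting graph is simple and $D$-regular.
\end{proof}

\subsection{Construction}
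Choose $J$ such that $N:=4^J$ satisfies $D/4<N\leq D$. For $0\leq j\leq J$, let $s_j:=4^{J-j}$ and $f_j:=(s_j-1)/3$. Let $A_0$ and $B_0$ be sets of size $N$ on opposite sides. We begin by joining each of them completely to its own set of $D-f_0$ new vertices.

The input continues with rounds $0,\ldots,J-1$. After $j$ rounds, $A_0\cup B_0$ is partitioned into \emph{clusters} $(A,B)$ with $A\subseteq A_0$, $B\subseteq B_0$ and $|A|=|B|=s_j$. No edge inside a cluster has arrived, and all vertices in $A_0\cup B_0$ have degree $D-f_j$. Initially, $(A_0,B_0)$ is the only cluster. In round $j$, we treat every cluster $(A,B)$ as follows.
\begin{enumerate}[label=(\alph*)]
\item Split $A$ into halves $A^1,A^2$ and $B$ into halves $B^1,B^2$, independently and uniformly at random.
\item For $a\in\{1,2\}$, split $A^a$ into halves $A^a_1,A^a_2$ and $B^a$ into halves $B^a_1,B^a_2$ by a fixed rule. Present all edges between $A^a_1$ and $B^a_2$ and all edges between $A^a_2$ and $B^a_1$.
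\end{enumerate}
The four pairs $(A^a_i,B^a_i)$ become clusters. Every vertex in $A_0\cup B_0$ gains $s_j/4=f_j-f_{j+1}$ edges, as required. Since $f_J=0$, all these vertices have degree $D$ in the end.

For a vertex set $A$, let $X_j(A)$ be the number of its vertices that are uncovered after $j$ rounds. The random split in (a) has no effect if $A$ is completely covered or completely uncovered. We show that the algorithm cannot afford either, because the input might continue differently.

\begin{lemma}\label{lem:mixed}
Suppose that $s_j\geq D^{2/3}$, and let $(A,B)$ be a uniformly random cluster after $j$ rounds. Then, with probability at least $3/4$,
\begin{equation}\label{eq:mixed}
\frac{s_j^2}{8D}\leq X_j(A)\leq\frac{s_j}{2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $s:=s_j$ and $f:=f_j$. Consider the following alternative continuation after $j$ rounds, which does not affect the distribution of $X_j(A)$.

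First, present a complete bipartite graph between a set $Q$ of $D$ new vertices on the side of $B_0$ and a set $Q'$ of $D-f$ new vertices on the side of $A_0$. Let $F$ be the number of vertices in $Q$ that are uncovered at this point. Then $F-f$ is the number of uncovered vertices in $Q'$. So $F\geq f$, and $\bE[F-f]\leq U$ by Lemma~\ref{lem:completion}.

Next, choose a uniformly random injection $\iota\colon A_0\to Q$. For every cluster $(A',B')$, let $Y(A')$ be the current number of uncovered vertices in $\iota(A')$. Then present an $f$-regular bipartite graph between $A'$ and $\iota(A')$. Afterwards, all vertices in $A'\cup\iota(A')$ have degree $D$, and at least $|X_j(A')-Y(A')|$ of them are uncovered. There are $N/s$ clusters, so Lemma~\ref{lem:completion} gives $\bE|X_j(A)-Y(A)|\leq sU/N$.

Given $F$, the variable $Y(A)$ is hypergeometric with mean $sF/D$ and variance at most $sF/D$. For $\nu:=sf/D$, we conclude that
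\[
\bE|X_j(A)-\nu|\leq\frac{sU}{N}+\sqrt{\frac{s(f+U)}{D}}+\frac{sU}{D}.
\]
Since $f\geq s/4\geq D^{2/3}/4$, we have $U=o(f)$ and $\nu\geq D^{1/3}/4$. So the right side is $o(\nu)$ as $D\to\infty$. By Markov's inequality, $\nu/2\leq X_j(A)\leq3\nu/2$ with probability at least $3/4$. As $s/4\leq f\leq D/3$, this implies~\eqref{eq:mixed}.
\end{proof}

\subsection{Accumulating the imbalance}
The \emph{imbalance} of a pair $(A,B)$ of equally large sets is the number of uncovered vertices in $A$ minus the number in $B$, divided by $|A|$. Let
\[
\lambda:=\sqrt{\frac{\log D}{D}}\qquad\text{and}\qquad\psi(x):=\sqrt{x^2+\lambda^2}-\lambda.
\]
The function $\psi$ is convex, $0\leq\psi(x)\leq|x|$, and $\psi''(x)\geq1/(12\lambda)$ for $|x|\leq2\lambda$. Let $\beta_j$ be the imbalance of a uniformly random cluster after $j$ rounds, and let $\Psi_j:=\bE[\psi(\beta_j)]$. The final clusters consist of two vertices of degree $D$, so Lemma~\ref{lem:completion} gives
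\begin{equation}\label{eq:final}
\Psi_J\leq\bE|\beta_J|\leq U/N\leq4\cdot10^{-7}\lambda.
\end{equation}

\begin{lemma}\label{lem:increment}
For $0\leq j<J$, we have $\Psi_{j+1}\geq\Psi_j$. If $s_j\geq D^{2/3}$, then
\[
\Psi_{j+1}\geq\Psi_j+\frac{1}{2\cdot10^5D\lambda}.
\]
\end{lemma}

\begin{proof}
Let $s:=s_j$, and condition on the first $j$ rounds and on the random cluster $(A,B)$. Let $\xi:=(X_j(A^1)-X_j(A^2))/s$ and $\xi':=(X_j(B^1)-X_j(B^2))/s$. These variables are independent and symmetric. The pairs $(A^1,B^1)$ and $(A^2,B^2)$ have imbalances $\beta_j+(\xi-\xi')$ and $\beta_j-(\xi-\xi')$.

Every edge of round $j$ that meets $A^a\cup B^a$ joins $A^a$ to $B^a$. So the imbalance of $(A^a,B^a)$ does not change during the round, whatever the algorithm selects. After the round, it is the average of the imbalances of the two new clusters inside this pair. We apply Jensen's inequality, first to this average and then to $\xi'$. This yields
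\begin{equation}\label{eq:jensen}
\Psi_{j+1}-\Psi_j\geq\bE[\Gamma],\qquad\text{where }\Gamma:=\frac{\psi(\beta_j+\xi)+\psi(\beta_j-\xi)}{2}-\psi(\beta_j)\geq0,
\end{equation}
and proves the first statement.

Now let $s\geq D^{2/3}$. By the first statement and~\eqref{eq:final}, we have $\bP[|\beta_j|>\lambda]\leq\Psi_J/\psi(\lambda)\leq1/4$. Hence, by Lemma~\ref{lem:mixed}, with probability at least $1/2$ both $|\beta_j|\leq\lambda$ and~\eqref{eq:mixed} hold. Condition on such an outcome, and let $X:=X_j(A)$.

We generate the split of $A$ by pairing its vertices uniformly at random and then placing a random vertex of each pair in $A^1$. Let $W$ be the number of pairs with exactly one uncovered vertex. Then $W\leq X$ and $\bE[W]=X(s-X)/(s-1)\geq X/2$. So $W\geq X/4$ with probability at least $1/3$. Given the pairing, $s\xi$ is a sum of $W$ independent uniform signs, which has fourth moment at most $3W^2$. By the Paley--Zygmund inequality, $(s\xi)^2\geq W/2$ with probability at least $1/12$. Thus, with probability at least $1/36$,
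\[
\xi^2\geq\frac{X}{8s^2}\geq\frac{1}{64D}.
\]
By convexity, $\Gamma$ is non-decreasing in $|\xi|$. Moreover, $\Gamma\geq\xi^2/(24\lambda)$ if $|\xi|\leq\lambda$. Since $1/(64D)\leq\lambda^2$, we obtain
\[
\bE[\Gamma]\geq\frac12\cdot\frac1{36}\cdot\frac{1}{64\cdot24\,D\lambda}\geq\frac{1}{2\cdot10^5D\lambda}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}~\textup{(ii)}]
At least $\frac13\log_4D-1\geq\frac15\log D$ rounds satisfy $s_j\geq D^{2/3}$. Lemma~\ref{lem:increment} therefore gives $\Psi_J\geq10^{-6}(\log D)/(D\lambda)=10^{-6}\lambda$. This contradicts~\eqref{eq:final}.
\end{proof}

\section{Proofs for the main theorems}\label{sec:main}

We start with the upper bounds.

\begin{proof}[Proof of Theorem~\ref{thm:upper} and Theorem~\ref{thm:matching}~\textup{(i)}]
By Theorem~\ref{thm:technical}, the function $g(x)=C((\log x)/x)^{1/k}$ is attainable for linear $k$-graphs. In Lemma~\ref{lem:reduction}, we then have $4(\ell+1)\leq x_*=O(\ell)$. So the palette has size at most
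\[
D+O\bigl(D^{1-1/k}(\log D)^{1/k}+\ell\log(2+D/\ell)\bigr).
\]

For Theorem~\ref{thm:upper}, we may assume that $D\leq n^k$, as otherwise every edge can get its own color. Let $\ell:=10k\log n$, and give a new color to every edge that would remain uncolored. The expected number of such edges is at most $n^k\cdot4kn^{2k}\cdot n^{-10k}\leq1/n$. This proves both assertions.

For Theorem~\ref{thm:matching}~(i), let $\ell:=10\log D$. Choose a uniformly random color from the palette in advance, and select the edges that receive it. The claim follows since each edge is colored with probability at least $1-4kD^{-8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codegree}]
We show that for large $C'=C'(k)$, the function $g(x)=C'(\mu/x)^{1/(k+2)}$ is attainable for the $k$-graphs in which every pair lies in at most $\mu$ edges. Then $x_*=O(\ell+\mu)$ in Lemma~\ref{lem:reduction}, and the theorem follows as in the previous proof.

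Let $\eps:=(\mu/x)^{1/(k+2)}$. By the choice of $C'$, we may assume that $\eps$ is small. Mark each arriving edge independently with probability $\gamma:=\eps/\mu$, and note that $\gamma x=\eps^{-(k+1)}$. Drop a marked edge if it shares two vertices with an earlier marked edge, or if one of its vertices lies in more than $(1+\eps)\gamma x$ earlier marked edges. By the union bound and Chebyshev's inequality, a marked edge is dropped with probability at most $k^2\gamma\mu+k/(\eps^2\gamma x)=O(\eps)$.

The remaining marked edges form a linear $k$-graph with maximum degree at most $x':=(1+\eps)\gamma x+1$. We pass them to the algorithm from Theorem~\ref{thm:technical}. It covers $v$ with probability at least
\[
\frac{(1-O(\eps))\gamma d(v)}{x'}-C\Bigl(\frac{\log x'}{x'}\Bigr)^{1/k}\geq\frac{d(v)}{x}-O(\eps).\qedhere
\]
\end{proof}

For the lower bounds, number the colors of an algorithm in the order of their first use. If $X$ colors are used, then a vertex of degree $D$ misses at most $X-D$ of the first $D$ colors. Choosing one of these $D$ colors uniformly in advance gives the following observation.

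\begin{observation}\label{obs:color}
Suppose that an online coloring algorithm uses in expectation at most $D+q$ colors on every input from some class. Then some online matching algorithm leaves each vertex of degree $D$ in these inputs uncovered with probability at most $q/D$.
\end{observation}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The upper bound follows from Theorem~\ref{thm:upper}. Suppose that $D+q$ colors suffice in expectation for some $n\geq12D$. Adding isolated vertices and using Observation~\ref{obs:color}, we obtain an algorithm that leaves in expectation at most $12q$ vertices uncovered in every $D$-regular graph on $12D$ vertices. By Theorem~\ref{thm:matching}~(ii), we have $12q>10^{-7}\sqrt{D\log D}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $f:=\lfloor D^{1-1/k}/4\rfloor$ and $q:=f/(4k)$. It suffices to rule out a matching algorithm as in Observation~\ref{obs:color}. Suppose that one exists.

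For $1\leq j\leq k$, take sets $V_j$ and $V_j'$ of sizes $D$ and $D-f$, all disjoint. For each pair in $V_j\times V_j'$, present an edge that consists of this pair and $k-2$ new vertices. Let $X_j$ be the number of uncovered vertices in $V_j$ afterwards. Then $X_j-f$ is the number of uncovered vertices in $V_j'$, and these have degree $D$. So $X_j\geq f$ and $\bE[X_j-f]\leq q$. Hence the event $\mathcal E$ that $X_j\leq2f$ for all $j$ has probability at least $1-kq/f=3/4$.

Now choose independent uniformly random bijections $\iota_j\colon\mathbb Z_D\to V_j$, and present the edges
\[
\{\iota_1(a),\iota_2(a+b),\ldots,\iota_k(a+(k-1)b)\}\qquad\text{with }a\in\mathbb Z_D\text{ and }1\leq b\leq f.
\]
Since $(k-1)f<D$, any two vertices of such an edge determine $a$ and $b$. Thus the input is linear. It has at most $k^2D^2$ vertices, and all vertices in the sets $V_j$ now have degree $D$.

Given any outcome of the first part in $\mathcal E$, the expected number of new edges that contain no previously covered vertex is at most $fD(2f/D)^k\leq f/4$. Only these edges can be selected. So the expected number of vertices in $V_1$ that are never covered is at least $\frac34\cdot\frac34f>q$. But by assumption, this number is at most $D\cdot q/D=q$.
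\end{proof}

\section{Concluding remarks}

For $k\geq3$, our upper and lower bounds for the error term differ by a factor of order $(\log D)^{1/k}$. The imbalances in Section~\ref{sec:splitting} are far smaller than $D^{-1/k}$ in this case, so that argument does not help. We expect that the logarithm can be removed for $k\geq3$, which would make graphs exceptional.

The exponent $1/(k+2)$ in Theorem~\ref{thm:codegree} comes from the reduction to linear hypergraphs, and we have not tried to optimize it. The natural guess for the optimal exponent is $1/k$.

Finally, for $n>\exp(\sqrt{D/\log D})$, the lower bound in Theorem~\ref{thm:graphs} remains valid, but the term involving $\log n$ in Theorem~\ref{thm:upper} takes over. The order of $\chi_2(n,D)-D$ remains open in much of this range. By~\cite{BSVW25}, this term is not optimal when $D$ is close to $\log n$.

\end{document}
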